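\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\osc}{\mathrm{osc}}

\begin{document}

\title{On the ergodicity of affine and singular cocycles\\ over interval exchange transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $T$ be an interval exchange transformation of $[0,1)$. Let $\varphi$ be a function of zero mean which is piecewise absolutely continuous, apart from logarithmic or integrable power singularities at the ends of the exchanged intervals. We prove that, for almost every $T$, the skew product $(x,t)\mapsto(Tx,t+\varphi(x))$ is ergodic as soon as $\varphi$ has a singularity, or has none and has a nonzero sum of jumps. No symmetry is required of $T$ or $\varphi$, and the sums of $\varphi$ may grow like a power. If all the inner ends are singular, with the same sign, the ergodicity of $T$ suffices.

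It follows that, for almost every locally Hamiltonian flow on a closed surface, the real extension of a minimal component by a smooth function of zero mean is ergodic whenever the function is nonzero at one saddle. In higher genus this was known only for functions in a subspace of finite codimension, or under symmetry assumptions.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $T$ be an interval exchange transformation of $I=[0,1)$ and let $\mu$ be the Lebesgue measure. A function $\varphi:I\to\R$ is called an \emph{ergodic cocycle} if $T_\varphi(x,t)=(Tx,t+\varphi(x))$ is ergodic for $\mu\times dt$. We consider functions of zero mean of the form
\begin{equation}\label{form}
\varphi=g+h,\qquad h=\sum_{s,\kappa}C_{s,\kappa}\,\sigma_\kappa(u_s).
\end{equation}
Here $g$ is piecewise absolutely continuous, the sum is finite, $u_s$ is the distance to an end of an exchanged interval, $\sigma_0(u)=-\log u$, and $\sigma_\kappa(u)=u^{-\kappa}$ for $0<\kappa<1$ (precise conventions are given in Section~\ref{cocycles}). The simplest example is the affine cocycle $x-\frac12$.

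These skew products are the return maps of the flows
\begin{equation}\label{ext}
\dot y=X(y),\qquad \dot t=f(y),\qquad (y,t)\in M\times\R,
\end{equation}
where $X$ is an area-preserving vector field on a closed surface $M$ and $f$ is a smooth function. The problem addressed here is whether, for a typical $X$, the flow (\ref{ext}) is ergodic for every $f$ of zero mean which does not vanish at all the saddles.

Over rotations, Pask \cite{Pa} proved ergodicity when $h=0$ and $g$ has a nonzero sum of jumps. The symmetric logarithm was treated by Fr\k{a}czek and Lema\'nczyk \cite{FrL}, and the asymmetric one, for almost every rotation, by Fayad and Lema\'nczyk \cite{FaL}. In higher genus the Denjoy--Koksma inequality fails and ergodic sums typically deviate like a power of time \cite{Zo97,Fo}. This has been circumvented in two ways. The first is to restrict to a subspace of finite codimension on which the deviations disappear. It was used in \cite{CF,FU12} for exchanges of periodic type, and by Fr\k{a}czek and Ulcigrai \cite{FU24} for almost every minimal flow with simple saddles. The second is to take a symmetric permutation and an antisymmetric cocycle, so that sums cancel. It was used for $x-\frac12$ over every ergodic symmetric exchange \cite{BTW}, for logarithmic cocycles \cite{BTU}, and for more general singularities \cite{BFT}. As far as we know, even the ergodicity of $x-\frac12$ over almost every exchange with a given irreducible permutation was open.

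We remove both restrictions. For almost every $T$, \emph{every cocycle (\ref{form}) of zero mean is ergodic, unless $h=0$ and $\int g'\,d\mu=0$} (Corollary~\ref{summary}). If the singularities have constant sign and occur at all the inner ends, no diophantine condition is needed (Theorem~\ref{convex}). Theorem~\ref{flows} then answers the above problem positively, in every genus, allowing saddle loops and perfect multiple saddles. The exceptional case of Corollary~\ref{summary}, which contains the smooth coboundaries, is not studied here.

The method comes from the work of Conze and Pi\c{e}kniewska \cite{CP} on rotations. In \cite[\S4.1]{CP}, which builds on \cite{LPV}, the sums of an affine cocycle are sheared across their intervals of continuity, and this produces a line of essential values. In \cite[\S3.4]{CP}, the discontinuities of the $n$-th sum are magnified by the factor $n$, and an essential value is read off from an isolated cluster of the limiting pattern. We magnify the singularities in the same way. One isolated singularity prevents the magnified sum from being flat, and so forces a shear.

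In \cite{CP} these arguments are applied at times when all the sums are bounded. We have no such times. We show instead that individual orbits return to a bounded height in a positive proportion of the dyadic time scales (Proposition~\ref{scales}), whereas the shear is present in a proportion close to one. The use of quantitative recurrence in place of bounded sums is due to Chaika and Robertson \cite{CR}, who treated typical step functions over linearly recurrent exchanges; see also \cite{ABT}. The telescoping over scales in our count resembles the local entropy averages of \cite{HS}.

\section{Preliminaries}

\subsection{Interval exchange transformations}\label{iet}

Let $d\ge2$ and let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$, that is, one which preserves no set $\{1,\dots,i\}$ with $0<i<d$. For $\lambda\in\R^d$ and $0\le i\le d$ put
$$a_i=\sum_{j\le i}\lambda_j,\qquad b_i=\sum_{\pi(j)\le i}\lambda_j .$$
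If $\lambda$ has positive entries with sum 1, the exchange $T$ translates $I_i=[a_{i-1},a_i)$ by
\begin{equation}\label{transl}
b_{\pi(i)}-a_i=b_{\pi(i)-1}-a_{i-1}.
\end{equation}
``Almost every $T$'' means every $\pi$ and Lebesgue almost every $\lambda$.

Each interval $I_i$ has a left and a right \emph{side}. If $s$ is one of them, $e_s$ denotes the corresponding end ($a_{i-1}$ or $a_i$), and we set
$$u_s(x)=|x-e_s|\ \text{ for }x\in I_i,\qquad u_s(x)=\infty\ \text{ for }x\notin I_i .$$
The side $s$ is \emph{inner} if $e_s\notin\{0,1\}$. The following lemma is a variant of an argument of Keane \cite{Ke}.

\begin{Lemma}\label{keane}
Suppose that $\lambda_1,\dots,\lambda_d$ are independent over $\Q$. Let $s,s'$ be inner sides, both left or both right. If $u_s(x)<\infty$ and $n\ge1$, then $u_s(x)\ne u_{s'}(T^nx)$.
\end{Lemma}
\begin{proof}
Write $e_s=a_i$, $e_{s'}=a_{i'}$ and $T^kx\in I_{j_k}$. Equality would give
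$$\sum_{0\le k<n}(b_{\pi(j_k)}-a_{j_k})=a_{i'}-a_i .$$
Both sides are linear forms in $\lambda$ with integer coefficients, so they agree on all of $\R^d$. Evaluate them at the vector $(\pi(j)-j)_j$. At this vector $b_j\le0\le a_j$ for all $j$, and $a_{i'}>0$ by irreducibility. By (\ref{transl}), the $k$-th term is at most $-\max(a_{j_k-1},a_{j_k})$. Since $j_0\in\{i,i+1\}$, the left side is at most $-a_i$, a contradiction.
\end{proof}

We use the Rauzy--Veech induction with Zorich's acceleration, in the following form (\cite{Ve,Zo96}; see also \cite{Vi} and \cite[\S1.2]{MMY}).

\medskip
1) For almost every $T$ there are decreasing intervals $[0,\ell_r)$, with $\ell_0=1$, on which $T$ induces an exchange of $d$ intervals $I^{(r)}_\alpha$, with lengths $\lambda^{(r)}_\alpha$ and return times $q^{(r)}_\alpha$. The \emph{floors} $T^jI^{(r)}_\alpha$, $0\le j<q^{(r)}_\alpha$, are intervals. They partition $I$, and each lies in one $I_i$. The floors with a given $\alpha$ form a \emph{tower}, and an orbit segment from its base to its top is a \emph{column}.

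2) For $r<r'$, a column of step $r'$ is a concatenation of columns of step $r$. Let $B(r,r')_{\alpha\beta}$ be the number of columns of the tower $\beta$ in a column of the tower $\alpha$. This integer matrix is unimodular, and all its entries are positive for $r'$ large.

3) The map $\cZ$ which sends $T$ to the rescaled exchange induced on $[0,\ell_1)$ preserves an ergodic probability $\nu$. This measure is equivalent to Lebesgue measure on the simplices of the Rauzy class of $\pi$, and $\log\|B(0,1)\|$ is $\nu$-integrable.

\medskip
In particular $\vartheta=\log(1/\ell_1)$ is positive and integrable. By the ergodic theorem, almost surely
\begin{equation}\label{growth}
\frac1r\log\frac1{\ell_r}\to\int\vartheta\,d\nu,\qquad \max_\alpha q^{(r)}_\alpha\le e^{Cr}\ \text{ for some }C .
\end{equation}

\subsection{Essential values and shearing}

Put $\varphi_n=\sum_{0\le k<n}\varphi\circ T^k$ for $n\ge0$ and $\varphi_n=-\sum_{n\le k<0}\varphi\circ T^k$ for $n<0$. The finite essential values of $\varphi$ are the common periods, in the variable $t$, of the $T_\varphi$-invariant functions \cite{Sc}. We shall work directly with such periods.

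\begin{Def}
A sequence of real $C^1$ functions $Q_j$ on $[0,1]$, with $Q_j(0)=0$, is \emph{shearing} if there is $\theta\in(0,1]$ such that, for all large $j$ and all $t\in(0,1]$,
\begin{equation}\label{shear}
\max_{[0,1]}|Q_j|\ge\theta,\qquad \theta\,t\max_{[0,t]}|Q_j'|\le\max_{[0,t]}|Q_j| .
\end{equation}
\end{Def}

\begin{Lemma}\label{examples}
A sequence of real functions with $Q_j(0)=0$ is shearing in each of the following cases.

1) $Q_j=\Lambda_jP_j$, where $\Lambda_j\ge1$ and the $P_j$ are holomorphic on $\{|y|<2\}$ and converge locally uniformly to a function $P\not\equiv0$.

2) $M_j\le Q_j''\le CM_j$ on $[0,1]$, with $\inf_jM_j>0$.
\end{Lemma}
\begin{proof}
1) We may take $\Lambda_j=1$. Let $m$ be the order of the zero of $P$ at 0, and let $p_j$ be the Taylor polynomial of degree $m$ of $P_j$. For large $j$ its leading coefficient is bounded away from 0. All norms on polynomials of degree at most $m$ are equivalent, so after rescaling
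$$\max_{[0,t]}|p_j|\ge c\,t^m,\qquad t\max_{[0,t]}|p_j'|\le C\max_{[0,t]}|p_j| .$$
On $[0,t]$ we have $|P_j-p_j|+t|P_j'-p_j'|\le Ct^{m+1}$. This gives the second inequality of (\ref{shear}) for $t\le t_0$, with $t_0>0$ independent of $j$. It also shows that $\max_{[0,t_0]}|P_j|$ is bounded below. As the $P_j'$ are uniformly bounded on $[0,1]$, the rest of (\ref{shear}) follows.

2) From $Q_j(t)-2Q_j(t/2)\ge M_jt^2/4$ we get $\max_{[0,t]}|Q_j|\ge M_jt^2/12$. Moreover $t\max_{[0,t]}|Q_j'|\le|Q_j(t)|+CM_jt^2$.
\end{proof}

\begin{Prop}\label{criterion}
Let $T$ be an ergodic interval exchange and let $\varphi$ be measurable. Suppose that, for every Borel set $A$ with $\mu(A)\ge\frac12$, there are points $x_j\in A$, integers $n_j$, nonzero reals $\rho_j\to0$ and a shearing sequence $(Q_j)$ such that:

(i) $T^{n_j}x_j\in A$ and $|\varphi_{n_j}(x_j)|\le1$;

(ii) $T^{n_j}$ is a translation on the interval $x_j+\rho_j[0,1]\subset I$;

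(iii) $\varphi_{n_j}(x_j+\rho_jy)-\varphi_{n_j}(x_j)-Q_j(y)\to0$ uniformly for $y\in[0,1]$.

\noindent Then $\varphi$ is ergodic.
\end{Prop}
\begin{proof}
Let $F$ be a bounded invariant function. Convolving in $t$ with an approximate identity, we may assume that $F_x=F(x,\cdot)$ is continuous. Then $x\mapsto F_x$ is measurable for the topology of locally uniform convergence, and on an invariant set $I^*$ of full measure
\begin{equation}\label{inv}
F_{T^nx}(t+\varphi_n(x))=F_x(t)\qquad(n\in\Z,\ t\in\R).
\end{equation}
Since $T$ is ergodic, it suffices to show that $F_x$ is constant for almost every $x$. If this is false, $F_x$ is non-constant for almost every $x$. By Lusin's theorem there is then a compact set $K\subset I^*$, with $\mu(K)>\frac12$, on which $x\mapsto F_x$ is continuous and each $F_x$ is non-constant. By the density theorem and Egorov's theorem there is $A\subset K$, with $\mu(A)\ge\frac12$, such that
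\begin{equation}\label{density}
\mu([x-r,x+r]\setminus K)/r\to0\quad\text{as }r\to0,\text{ uniformly for }x\in A .
\end{equation}
Apply the hypothesis to this set $A$.

Fix $0<\eta\le\theta/2$ and let $t_j$ be the least $t$ with $|Q_j(t)|=2\eta$. By (\ref{shear}), $\eta\le|Q_j|\le2\eta$ on $J_j=[(1-\theta/2)t_j,t_j]$. Use (\ref{density}) at the points $x_j$ and $T^{n_j}x_j$, with $r=|\rho_j|t_j$. For large $j$ it gives $v_j\in\rho_jJ_j$ such that
$$x_j+v_j\in K,\qquad T^{n_j}(x_j+v_j)=T^{n_j}x_j+v_j\in K .$$
Along a subsequence, $x_j\to x\in K$, $T^{n_j}x_j\to x'\in K$, $\varphi_{n_j}(x_j)\to a$ and $\varphi_{n_j}(x_j+v_j)\to a+b$, where $\eta\le|b|\le2\eta$. Passing to the limit in (\ref{inv}), at $x_j$ and at $x_j+v_j$, we obtain
$$F_{x'}(t+a)=F_x(t)=F_{x'}(t+a+b).$$
Thus $b$ is a period of $F_{x'}$.

Now let $\eta\to0$. The points $x'$ accumulate at some $x^*\in K$, and $F_{x^*}$ is a locally uniform limit of functions with nonzero periods tending to 0. Hence $F_{x^*}$ is constant, a contradiction.
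\end{proof}

\subsection{Scales of recurrence}

By Atkinson's theorem \cite{At}, $T_\varphi$ is conservative if $T$ is ergodic and $\varphi$ is integrable with zero mean. We need to know at how many scales the returns occur.

\begin{Prop}\label{scales}
Let $T$ be an invertible measure-preserving map of a probability space. Suppose that $\|\varphi_n\|_1\le Cn^\gamma$ for $n\ge1$, where $0\le\gamma<1$. Given $A$ with $\mu(A)>0$, let $A_l$ be the set of $x\in A$ for which there is $n$ with
$$2^l\le|n|<2^{l+1},\qquad T^nx\in A,\qquad|\varphi_n(x)|<1 .$$
Then
$$\liminf_{L\to\infty}\frac1L\sum_{0\le l<L}\mu(A_l)\ge\frac{(1-\gamma)^2}{40}\,\mu(A).$$
\end{Prop}
\begin{proof}
Let $\tilde\mu=\mu\times dt$ and $\tilde A=A\times[0,1)$. For $z\in\tilde A$ put
$$m_l(z)=\#\{|n|<2^l:\ T_\varphi^nz\in\tilde A\}.$$
Let $f_l=1/m_l$ on $\tilde A$ and $f_l=0$ elsewhere. If an orbit segment of length $2^l$ meets $\tilde A$ exactly $p$ times, then $m_l\ge p$ at each visit. So \emph{the sum of $f_l$ along any orbit segment of length $2^l$ is at most 1}. We use this twice.

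First, by invariance of $\tilde\mu$,
\begin{equation}\label{doubling}
\int_{\tilde A}\frac{m_{l+1}}{m_l}\,d\tilde\mu=\int_{\tilde A}\ \sum_{|n|<2^{l+1}}f_l\circ T_\varphi^{-n}\,d\tilde\mu\le4\mu(A).
\end{equation}
Second, for $N=2^L$ and any $H>0$,
$$N\int f_L\,d\tilde\mu\le\tilde\mu\Big(\bigcup_{0\le n<N}T_\varphi^{-n}\tilde A\Big)\le2H+1+\sum_{0\le n<N}\mu(|\varphi_n|>H).$$
The last sum is at most $CN^{1+\gamma}/H$. Taking $H=N^{(1+\gamma)/2}$, we get $\int f_L\,d\tilde\mu=O(N^{-(1-\gamma)/2})$. By Jensen's inequality,
\begin{equation}\label{lower}
\int_{\tilde A}\log m_L\,d\tilde\mu\ge\mu(A)\,\frac{1-\gamma}2\,L\log2-O(1).
\end{equation}

On the other hand, $m_0=1$, and $m_{l+1}=m_l$ outside $A_l\times[0,1)$. Using $\log v\le\sqrt v$, the Cauchy--Schwarz inequality and (\ref{doubling}), we find
\begin{align*}
\int_{\tilde A}\log m_L\,d\tilde\mu&=\sum_{l<L}\int_{A_l\times[0,1)}\log\frac{m_{l+1}}{m_l}\,d\tilde\mu\\
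&\le\sum_{l<L}2\sqrt{\mu(A_l)\mu(A)}\le2\Big(L\,\mu(A)\sum_{l<L}\mu(A_l)\Big)^{1/2}.
\end{align*}
Compare with (\ref{lower}), and note that $(\log2)^2/16>1/40$.
\end{proof}

\section{Cocycles over an interval exchange}\label{cocycles}

In (\ref{form}) we agree that $\sigma_\kappa(\infty)=0$ and that $s$ runs over the \emph{inner} sides. The function $g$ is absolutely continuous, with integrable derivative, on each interval of some finite partition of $I$. This partition need not be that of $T$. We put $S(g)=\int g'\,d\mu$, which is minus the sum of the jumps of $g$ on the circle. We denote by $\Delta$ the finite set formed by $a_0,\dots,a_d$ and the ends of the intervals of this partition.

\begin{Remark}\label{outer}
Singularities at 0 and 1 can be moved to inner sides. If $b$ is singular at 0 and supported near 0, then $b\circ T$ is cohomologous to $b$ and has the same singularity on the left side of $I_{\pi^{-1}(1)}$, which is inner. The same applies at 1. Our hypotheses concern the coefficients obtained after this reduction.
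\end{Remark}

\subsection{Well separated singularities}

The following notion plays the role of the well separated discontinuities of \cite[\S3.4]{CP}.

\begin{Def}
An integer $N$ is an \emph{$(R,\delta)$-separated scale} for $T$ if the following hold.

(S1) For each inner side $s$, every orbit segment of length $N$ contains a point at which $u_s\le R/N$.

(S2) If $s,s'$ are inner sides, both left or both right, $1\le n\le2N$, and both $u_s(x)$ and $u_{s'}(T^nx)$ are at most $2R/N$, then $|u_s(x)-u_{s'}(T^nx)|\ge\delta/N$.
\end{Def}

We consider two diophantine conditions on $T$.

\medskip
(D1) There are $C$ and $\gamma_0<1$ such that $\|\psi_n\|_\infty\le C\,V(\psi)\,n^{\gamma_0}$ for all $n\ge1$ and all $\psi$ of zero mean and bounded variation $V(\psi)$.

(D2) For every $\varepsilon>0$ there are $R,\delta>0$ such that the set of $l$ for which $2^l$ is $(R,\delta)$-separated has lower density at least $1-\varepsilon$.

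\medskip
Condition (D1) implies that $T$ is ergodic. It is well known to hold almost everywhere \cite{Zo97,MMY}. We include the short proof, since it uses the same sets as that of (D2).

\begin{Prop}\label{typical}
Almost every $T$ satisfies (D1) and (D2).
\end{Prop}
\begin{proof}
Let $p=p(T)$ be the least integer such that $B(0,p)$ has positive entries. For an integer $P\ge2$, let $E_P$ be the set of exchanges with
$$p\le P,\qquad\ell_1\ge1/P,\qquad\min_\alpha\lambda^{(p)}_\alpha\ge1/P .$$
Put $R=2P^2$. Let $E_{P,\delta}$ be the subset of $E_P$ on which $|\langle v,\lambda^{(p)}\rangle|\ge\delta$ for all $v\in\Z^d$ with $0<\|v\|_\infty\le4R+3$. Then $\nu(E_P)\to1$ as $P\to\infty$. Also $\nu(E_P\setminus E_{P,\delta})\to0$ as $\delta\to0$, because $\lambda^{(p)}$ almost surely has rationally independent entries. We take $T$ with rationally independent lengths, satisfying (\ref{growth}) and the ergodic theorem for the countably many functions used below ($\delta$ rational).

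Suppose that $\cZ^rT\in E_P$, and put $r'=r+p(\cZ^rT)$. At each step $\sum_\alpha\lambda_\alpha q_\alpha=1$, so the tallest tower of step $r$ has height at least $1/\ell_r$. Consequently
\begin{equation}\label{balanced}
\lambda^{(r')}_\alpha\ge\ell_r/P,\qquad1/\ell_r\le q^{(r')}_\alpha\le P/\ell_r\qquad\text{for all }\alpha .
\end{equation}

\emph{Proof of (D1).} Fix $P$ with $\nu(E_P)>0$. Let $\osc_r$ be the diameter of the set of averages of $\psi$ over the columns of step $r$. It is non-increasing in $r$, and it bounds the modulus of these averages because $\psi$ has zero mean. The sums of $\psi$ over two columns of the same tower differ by at most $V=V(\psi)$. If $\cZ^rT\in E_P$, then by (\ref{balanced}) a proportion at least $1/P$ of each column of step $r'$ is taken up by a column of the tallest tower of step $r$. Hence
$$\osc_{r+P}\le(1-1/P)\,\osc_r+V\ell_r .$$
Such $r$ have positive density and $\ell_r$ decays exponentially, so $\osc_r\le C'Ve^{-cr}$ for some $c>0$. Cutting an orbit into columns and using (\ref{growth}), we get $|\psi_n|\le C'Ve^{-cr}n+2Ve^{Cr}$. Now take $r=\lfloor(\log n)/(2C)\rfloor$.

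\emph{Proof of (D2).} For $N=2^l\ge2P$, let $r=r(l)$ be the largest integer with $N\ell_r\ge2P$. We claim that $N$ is $(R,\delta)$-separated if $\cZ^rT\in E_{P,\delta}$. In that case $2P\le N\ell_r\le R$, and (\ref{balanced}) gives
$$\lambda^{(r')}_\alpha\ge2/N,\qquad N/R\le q^{(r')}_\alpha\le N/2 .$$
An orbit segment of length $N$ contains a column of step $r'$, so it visits every floor of step $r$. One of these floors is adjacent to $e_s$ on the side $s$, and its length is at most $\ell_r\le R/N$. This proves (S1).

For (S2), let $\xi(x)$ be the distance from $x$ to the left end of its floor of step $r'$. We have $\xi(Tx)=\xi(x)$ unless $x$ is in a top floor. In that case $\xi(Tx)-\xi(x)$ is a combination of the $\lambda^{(r')}_\alpha$ with coefficients in $\{-1,0,1\}$. This happens at most $2R+1$ times in $2N$ steps. Next, if $u_s(x)\le2R/N$, then $e_s$ and $x-\xi(x)$ are ends of floors, with at most $R+1$ floors between them. The same holds for $e_{s'}$ and $T^nx-\xi(T^nx)$. Therefore
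$$u_s(x)-u_{s'}(T^nx)=\langle v,\lambda^{(r')}\rangle,\qquad v\in\Z^d,\quad\|v\|_\infty\le4R+3 .$$
By Lemma~\ref{keane}, $v\ne0$. So the modulus of this difference is at least $\delta\ell_r\ge\delta/N$, and the claim is proved.

A given $r$ equals $r(l)$ for at most $1+\vartheta(\cZ^rT)/\log2$ values of $l$. Moreover $r(l)/l\to\log2/\int\vartheta\,d\nu$. By the ergodic theorem, the upper density of the $l$ with $\cZ^{r(l)}T\notin E_{P,\delta}$ is at most
$$\Big(\int\vartheta\,d\nu\Big)^{-1}\int_{E_{P,\delta}^c}(\vartheta+\log2)\,d\nu .$$
This is less than $\varepsilon$ if we choose first $P$ large and then $\delta$ small.
\end{proof}

\subsection{Affine cocycles}

We first select returns around which the orbit has enough room.

\begin{Lemma}\label{select}
Let $T$ be ergodic and let $\varphi$ be of the form (\ref{form}), with $\|\varphi_n\|_1=O(n^\gamma)$ for some $\gamma\in[0,1)$. Put
$$\varepsilon=(1-\gamma)^2/400,\qquad c=\varepsilon/(20\,\#\Delta).$$
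Let $\mathcal L$ be a set of positive integers of lower density at least $1-\varepsilon$, and let $\mu(A)\ge\frac12$. Then there is a sequence of triples $(N,x,n)$, with $N=2^l\to\infty$ and $l\in\mathcal L$, such that for $\rho=c/N$:

(a) $x\in A$, $T^nx\in A$, $N\le|n|<2N$ and $|\varphi_n(x)|<1$;

(b) $\mathrm{dist}(T^kx,\Delta)>2\rho$ for $|k|\le2N$;

(c) $\sum_{|k|\le2N}\sum_s\big(u_s(T^kx)/\rho\big)^{-3/2}\le20d/\varepsilon$;

(d) $g_n(x+\rho y)-g_n(x)-S(g)\,n\rho y\to0$ uniformly for $y\in[0,1]$.
\end{Lemma}
\begin{proof}
Condition (b) fails on a set of measure at most $5N\cdot4\rho\,\#\Delta=\varepsilon$. When it holds, each $T^k$ with $|k|\le2N$ is a translation on $[x-2\rho,x+2\rho]$, and the image avoids $\Delta$.

On the set where (b) holds, each term in (c) has integral at most $\int_{2\rho}^\infty(u/\rho)^{-3/2}du\le2\rho$. The sum therefore has integral at most $5N\cdot2d\cdot2\rho\le20d$. So (c) fails on a further set of measure at most $\varepsilon$.

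For (d), put
$$W_N=\frac1N\max_{|n|\le2N}|(g')_n-nS(g)| .$$
By the ergodic theorem $W_N\to0$ almost everywhere. The convergence also holds in $L^1$, since $W_N$ is dominated by the uniformly integrable functions $2|S(g)|+\frac1N\sum_{|k|\le2N}|g'|\circ T^k$. Under (b), the expression in (d) is bounded by $N\int_x^{x+\rho}W_N\,d\mu$, whose mean is at most $c\|W_N\|_1$. Outside a third set of measure at most $\varepsilon$, it is thus bounded by $c\|W_N\|_1/\varepsilon$, which tends to 0.

Suppose that for all large $l\in\mathcal L$ the set $A_l$ of Proposition~\ref{scales} were contained in the union of these three sets. Then the upper limit of $\frac1L\sum_{l<L}\mu(A_l)$ would be at most $4\varepsilon$. But by that proposition the lower limit is at least $5\varepsilon$.
\end{proof}

\begin{Th}\label{affine}
Let $T$ be an ergodic interval exchange. Let $\varphi$ be piecewise absolutely continuous, with zero mean and $S(\varphi)\ne0$. If $\|\varphi_n\|_1=O(n^\gamma)$ for some $\gamma<1$, then $\varphi$ is ergodic. In particular, all such functions are ergodic over every $T$ satisfying (D1).
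\end{Th}
\begin{proof}
Apply Lemma~\ref{select} with $g=\varphi$ and $\mathcal L$ the set of all positive integers. The linear functions $Q(y)=S(\varphi)\,n\rho y$ have slopes of modulus at least $c|S(\varphi)|$, so they form a shearing sequence. Proposition~\ref{criterion} applies.
\end{proof}

\subsection{Logarithmic and power singularities}

\begin{Th}\label{singular}
Suppose that $T$ satisfies (D1) and (D2). Then every cocycle (\ref{form}) of zero mean with at least one nonzero coefficient $C_{s,\kappa}$ is ergodic.
\end{Th}
\begin{proof}
\emph{Step 1. Choice of the returns.} Replace each $u_s$ by $\max(u_s,\epsilon)$ in (\ref{form}). The new function has variation $O(1/\epsilon)$, and its $L^1$ distance to $\varphi$ is $O(\epsilon^b)$ for some $b>0$. By (D1),
$$\|\varphi_n\|_1=O(n^{\gamma_0}/\epsilon+n\epsilon^b).$$
With $\epsilon=n^{-(1-\gamma_0)/2}$ this is $O(n^\gamma)$ for some $\gamma\in[0,1)$. Let $\varepsilon$ be as in Lemma~\ref{select}, let $R,\delta$ be given by (D2), and let $\mathcal L$ be the set of $l$ for which $2^l$ is $(R,\delta)$-separated.

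Given $A$ with $\mu(A)\ge\frac12$, take the triples $(N,x,n)$ of that lemma. We omit their index. By (a), (b) and (d), the hypotheses (i)--(iii) of Proposition~\ref{criterion} hold with
$$Q(y)=S(g)\,n\rho y+h_n(x+\rho y)-h_n(x).$$
It remains to find a subsequence along which these functions are shearing. The constants below do not depend on the triple.

\emph{Step 2. The magnified pattern.} Let $k$ run over $[0,n)$ if $n>0$, and over $[n,0)$ if $n<0$. To each pair $(k,s)$ with $s$ inner and $u_s(T^kx)<\infty$ we attach the \emph{pole}
$$z=z_{k,s}=(e_s-T^kx)/\rho\in\R .$$
By (b) and (c),
\begin{equation}\label{poles}
|z|>2,\qquad\sum_{(k,s)}|z|^{-3/2}\le20d/\varepsilon .
\end{equation}
For $y\in[0,1]$ we have $u_s(T^kx+\rho y)=\rho|z|(1-y/z)$. Also $\sigma_\kappa''(u)=c_\kappa u^{-2-\kappa}$ with $c_\kappa>0$. Let $\kappa_0$ be the largest exponent which occurs with a nonzero coefficient, say $C_{s_0,\kappa_0}\ne0$. Then $Q''=\mathrm{sgn}(n)\,\rho^{-\kappa_0}U$, where
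\begin{equation}\label{U}
U(y)=\sum_{(k,s)}\ \sum_{\kappa\le\kappa_0}c_\kappa C_{s,\kappa}\,\rho^{\kappa_0-\kappa}\,|z|^{-2-\kappa}(1-y/z)^{-2-\kappa}.
\end{equation}
With principal branches, $U$ is holomorphic on the connected open set
$$\mathcal O=\C\setminus\{y\in\R:|y|\ge2\},$$
and each term of (\ref{U}) has modulus at most $c_\kappa|C_{s,\kappa}|\,|z-y|^{-2-\kappa}$. On a compact subset of $\mathcal O$, the ratio $|z-y|/|z|$ is bounded below. By (\ref{poles}), the functions $U$ are therefore locally uniformly bounded on $\mathcal O$.

\emph{Step 3. An isolated pole.} Since $|n|\ge N$, condition (S1) provides a pole $z_0=z_{k_0,s_0}$ with $|z_0|\le R/c$. Consider the pole $z$ of any other pair $(k,s)$. There are three cases.

If $z$ and $z_0$ have opposite signs, then $|z-z_0|>4$.

If they have the same sign and $|z|>2R/c$, then $|z-z_0|\ge R/c$.

Otherwise $s$ and $s_0$ are both left or both right, $0<|k-k_0|<2N$, and (S2) gives $|z-z_0|\ge\delta/c$.

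As $z_0$ is bounded, it follows that $|z-z_0|\ge\delta'|z|$ for a constant $\delta'>0$. Evaluate (\ref{U}) at $y=z_0+it$, with $0<t\le1$. By (\ref{poles}), the pairs other than $(k_0,s_0)$ contribute a quantity bounded independently of $t$. The contribution of $(k_0,s_0)$ has modulus at least
$$c_{\kappa_0}|C_{s_0,\kappa_0}|\,t^{-2-\kappa_0}-\sum_{\kappa<\kappa_0}c_\kappa|C_{s_0,\kappa}|\,t^{-2-\kappa},$$
which tends to infinity as $t\to0$. So there is a constant $t_0>0$ such that $|U(z_0+it_0)|\ge1$. The points $z_0+it_0$ stay in a compact subset of $\mathcal O$. By Montel's theorem, a subsequence of the functions $U$ converges locally uniformly on $\mathcal O$ to a function $U_\infty\not\equiv0$. This limit does not vanish identically on the disc $\{|y|<2\}$.

\emph{Step 4. Conclusion.} On this disc, let $V$ and $V_\infty$ be the second primitives of $U$ and $U_\infty$ which vanish at 0 together with their first derivatives. Then
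$$Q(y)=\alpha y+\mathrm{sgn}(n)\,\rho^{-\kappa_0}V(y),\qquad\alpha=Q'(0).$$
Put $\Lambda=\max(|\alpha|,\rho^{-\kappa_0})\ge1$. Along a further subsequence, $Q/\Lambda$ converges locally uniformly to $\alpha'y+\beta'V_\infty(y)$, where $\max(|\alpha'|,|\beta'|)=1$. This limit is not identically zero, because $V_\infty\not\equiv0$ and $V_\infty'(0)=0$. By part 1) of Lemma~\ref{examples}, the subsequence is shearing.
\end{proof}

Proposition~\ref{typical} and Theorems~\ref{affine} and~\ref{singular} give the following.

\begin{Cor}\label{summary}
For almost every interval exchange, every cocycle (\ref{form}) of zero mean is ergodic, unless all the $C_{s,\kappa}$ vanish and $S(g)=0$. In particular $x-\frac12$ is ergodic. The set of full measure does not depend on the cocycle.
\end{Cor}

\subsection{Singularities of constant sign}

When the singularities cannot cancel, every late return can be used.

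\begin{Th}\label{convex}
Let $T$ be any ergodic interval exchange. Let $\mathcal S$ be a set of inner sides containing all the inner left sides, and put
$$w=\sum_{s\in\mathcal S}u_s^{-2-\kappa_s},\qquad\text{where }0\le\kappa_s<1 .$$
Suppose that $\varphi$ has zero mean, is $C^2$ on the interior of each $I_i$, and satisfies
\begin{equation}\label{H}
C^{-1}w-C\le\varphi''\le Cw+C
\end{equation}
for some $C>0$. Then $\varphi$ is ergodic.
\end{Th}
\begin{proof}
By (\ref{H}), $\varphi$ is integrable, so $T_\varphi$ is conservative. Let $\mu(A)\ge\frac12$. For almost every $x\in A$ there are infinitely many $n\ge1$ with $T^nx\in A$ and $|\varphi_n(x)|\le1$. We fix such an $x$ whose forward orbit is dense and avoids the $a_i$, and for which $w_n(x)/n\to\infty$. The last condition holds almost everywhere because $\int w\,d\mu=\infty$. Put
$$2\rho_n=\min\{u_s(T^kx):\ 0\le k<n,\ s\in\mathcal S\}.$$
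Then $\rho_n>0$ and $\rho_n\to0$.

For large $n$, each interval $[T^kx-\rho_n,T^kx]$ with $0\le k<n$ lies in the interior of some $I_i$. If $T^kx\notin I_1$, this follows from the definition of $\rho_n$. It remains to exclude $T^kx\le\rho_n$. For $k=0$ this is clear. For $k\ge1$, it would put $T^{k-1}x$ within $\rho_n$ of the left end of $I_{\pi^{-1}(1)}$, and that side belongs to $\mathcal S$.

Thus $T^n$ is a translation on $J=[x-\rho_n,x]$. For $y\in J$, $k<n$ and $s\in\mathcal S$, the values $u_s(T^ky)$ and $u_s(T^kx)$ differ by a factor at most 2. Hence $w_n(x)/8\le w_n(y)\le8w_n(x)$. For large $n$, (\ref{H}) gives
$$w_n(x)/(16C)\le\varphi_n''\le9C\,w_n(x)\quad\text{on }J .$$
Finally $w_n(x)\ge(2\rho_n)^{-2}$. By part 2) of Lemma~\ref{examples}, the functions $Q(y)=\varphi_n(x-\rho_ny)-\varphi_n(x)$ form a shearing sequence. We conclude by Proposition~\ref{criterion}.
\end{proof}

\emph{Example.} View an irrational rotation $T$ as an exchange of two intervals. The theorem applies to $\varphi\circ T$, which is cohomologous to $\varphi$, when
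$$\varphi(x)=-\log x-1\qquad\text{or}\qquad\varphi(x)=x^{-\kappa}-\frac1{1-\kappa},\quad0<\kappa<1 .$$
These cocycles are therefore ergodic over \emph{every} irrational rotation. For the first one this was proved in \cite{FaL} for almost every rotation.

\section{Application to locally Hamiltonian flows}

Let $M$ be a closed oriented surface with a smooth area form $\omega$. Let $X$ be a smooth vector field with finitely many zeros, such that $\eta=\iota_X\omega$ is closed. A zero is a \emph{perfect saddle} of multiplicity $m\ge2$ if $\eta=d\,\mathrm{Im}(z^m)$ in some smooth local coordinate $z$. By the Morse lemma, a non-degenerate saddle is a perfect saddle with $m=2$. We assume that every zero is a centre or a perfect saddle.

Up to fixed points and saddle connections, $M$ splits into finitely many periodic and minimal components (see \cite{Zo99,Ra}). We fix a minimal component $M'$ whose closure contains a saddle. Its saddles are, by definition, those in its closure.

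\subsection{Reduction to a cocycle}

Take a closed transversal in $M'$ and measure length on it by $\eta$. After multiplying $X$ by a constant, we may assume that its length is 1. Let $D$ be the finite set of its points whose forward orbit converges to a saddle before returning. The return map is a translation on each arc complementary to $D$. The images of these arcs have $\#D$ ends. One of these ends is outside $D$, since otherwise the arcs would be permuted and there would be periodic orbits. We cut the transversal at that point.

The return map becomes an interval exchange $T$ with $\{a_1,\dots,a_{d-1}\}=D$. Its permutation is irreducible by minimality. The lengths of its intervals are independent periods of $\eta$ relative to the saddles. As usual, \emph{almost every flow} refers to Lebesgue measure on the relative periods (see \cite{Ra,FU24}). Thus, for almost every flow, $T$ satisfies (D1) and (D2), and no separatrix joins two distinct saddles.

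For $f\in C^\infty(M)$, let $\varphi_f(x)$ be the integral of $f$ along the orbit of $x$ up to its first return. Then $\int\varphi_f\,d\mu=\int_{M'}f\,\omega$. The flow (\ref{ext}) is ergodic on $M'\times\R$ if and only if $\varphi_f$ is ergodic.

The orbits which start near an inner side $s$ follow a finite chain of separatrices before returning. We call the saddles of this chain, counted with repetition, the \emph{saddles of $s$}. Every saddle of $M'$ is a saddle of some inner side. Indeed, orbits of $M'$ pass arbitrarily close to it, and the corresponding return times are unbounded.

Expansions of the following kind are known \cite{FU12,FK}. We prove the version that we need.

\begin{Lemma}\label{local}
The function $\varphi_f$ has the form (\ref{form}). Its part $g$ is smooth on each $I_i$, up to the ends 0 and 1, except at the inner sides $s$, where $g''=o(u_s^{-2})$. Let $m$ be the largest multiplicity of a saddle of $s$. Then $C_{s,\kappa}=0$ for $\kappa>1-2/m$. The coefficient $C_{s,1-2/m}$ is a combination, with positive weights, of the values of $f$ at the saddles of $s$ of multiplicity $m$.
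\end{Lemma}
\begin{proof}
The parts of an orbit away from the saddles contribute smooth functions. So consider one passage near a saddle $p$ of multiplicity $m$, in a sector between two consecutive separatrices. There $\zeta=z^m$ is a coordinate with values in a half-plane, say $\zeta=v+iu$ with $u\ge0$. Since $\eta$ is invariant under holonomy, $u=u_s$ on the orbit considered. If $\omega$ has density $V>0$ in the coordinate $z$, the time element along the orbit is $m^{-2}V|\zeta|^{2/m-2}|dv|$. The passage therefore contributes
$$\int_{-v_0}^{v_0}G(z)\,|\zeta|^{2/m-2}\,dv,\qquad G=m^{-2}fV .$$

Write $G=G_0+\dots+G_{m-2}+\tilde G$, where $G_j$ is a homogeneous polynomial of degree $j$ and $\tilde G=O(|z|^{m-1})$. The function $K_j(v,u)=G_j(z)|\zeta|^{2/m-2}$ is smooth on the closed half-plane minus the origin. It is homogeneous of degree $-1-\kappa_j$, where $\kappa_j=1-(j+2)/m\in[0,1)$. Hence
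$$\frac d{du}\int_{-v_0}^{v_0}K_j\,dv=u^{-1-\kappa_j}\int_\R\partial_uK_j(v,1)\,dv-\int_{|v|>v_0}\partial_uK_j(v,u)\,dv .$$
These integrals converge, and the last one is smooth up to $u=0$. So $K_j$ contributes a multiple of $\sigma_{\kappa_j}(u)$ plus a smooth function. For $j=0$, both $\partial_u|\zeta|^{2/m-2}$ and $\sigma_{\kappa_0}'$ are negative. The coefficient of $\sigma_{\kappa_0}$ is therefore a positive multiple of $f(p)$.

For $k=1,2$, the $k$-th derivative in $u$ of $\tilde G(z)|\zeta|^{2/m-2}$ is $O(|\zeta|^{1/m-1-k})$. Thus the contribution of $\tilde G$ has first derivative $O(u^{1/m-1})$, which is integrable, and second derivative $O(u^{1/m-2})=o(u^{-2})$. Adding the contributions of the passages proves the lemma.
\end{proof}

\subsection{Ergodicity of the extensions}

\begin{Th}\label{flows}
Let $f\in C^\infty(M)$ satisfy $\int_{M'}f\,\omega=0$. The flow (\ref{ext}) is ergodic on $M'\times\R$ in each of the following cases.

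1) The exchange $T$ satisfies (D1) and (D2), no separatrix joins two distinct saddles of $M'$, and $f$ is nonzero at one saddle of $M'$ at least. The first two conditions hold for almost every flow.

2) The flow of $X$ is ergodic on $M'$, and $f$ is positive at all the saddles of $M'$, or negative at all of them.
\end{Th}
\begin{proof}
1) Let $p$ be a saddle with $f(p)\ne0$, and let $m$ be its multiplicity. It is a saddle of some inner side $s$. By the assumption on separatrices, $s$ has no other saddle. By Lemma~\ref{local}, $C_{s,1-2/m}\ne0$, and Theorem~\ref{singular} applies.

2) Replacing $f$ by $-f$ if necessary, assume that $f$ is positive at the saddles. By Lemma~\ref{local}, at each inner side $s$ the function $\varphi_f''$ is asymptotic to a positive multiple of $u_s^{-2-\kappa_s}$, for some $\kappa_s\in[0,1)$. Away from the inner sides it is bounded. So (\ref{H}) holds with $\mathcal S$ the set of all inner sides, and Theorem~\ref{convex} applies.
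\end{proof}

\begin{Remark}
The assumption on $f$ in case 1) cannot simply be dropped. If $f$ is the derivative along $X$ of a smooth function, then $f$ vanishes at every fixed point and (\ref{ext}) is conjugate to a trivial extension. For almost every flow, the theorem shows that the zero mean observables with a non-ergodic extension all lie in the closed proper subspace of those which vanish at every saddle of $M'$.
\end{Remark}

\medskip
\noindent\textbf{Question.} Is $x-\frac12$ ergodic over \emph{every} ergodic interval exchange? The answer is positive for symmetric permutations \cite{BTW}. Theorem~\ref{affine} gives it for any permutation, but needs a power saving in the ergodic theorem.

\end{document}
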